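\documentclass{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inte}{\int_{\mathbb{R}^2}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{frontmatter}
\title{Existence of baby Skyrmions of every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the planar Skyrme model with an axially symmetric potential and a massive vacuum. We prove that the energy attains its infimum in every homotopy class, for all values of the coupling constants, and that all binding inequalities are strict. The proof places two minimizers far apart and shows that their repulsive overlap is negligible compared with an interaction term whose sign can be chosen. The main step is to show that every nontrivial minimizer has a nonzero far field. No symmetry or smoothness of the minimizers is assumed.
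\end{abstract}
\end{frontmatter}

\section{Introduction}

This paper deals with the topological solitons of the planar Skyrme model. Its static energy is defined for maps $u=(u_1,u_2,u_3):\R^2\to S^2$ by
\begin{equation}\label{E}
E(u)=\inte\EE(u)\,dx,\qquad \EE(u)=|\nabla u|^2+\kappa J(u)^2+V(u_3),
\end{equation}
where $J(u)=u\cdot(\partial_1u\times\partial_2u)$. The model is the two-dimensional relative of Skyrme's model of nuclei, and its minimizers are called baby Skyrmions; see \cite{PSZ,We}. The Skyrme term $\kappa J^2$ prevents collapse and the potential $V$ prevents spreading. We always assume that $\kappa>0$ and
\begin{equation}\label{V}
V\in C^\infty([-1,1]),\qquad V\ge0,\qquad V(1)=0,\qquad V'(1)=-2m^2\ \text{ with }m>0.
\end{equation}
Thus $\n=(0,0,1)$ is a vacuum of mass $m$. Both standard potentials, $2m^2(1-u_3)$ and $m^2(1-u_3^2)$, satisfy (\ref{V}).

The energy is finite on
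\[
\X=\big\{u:\R^2\to S^2:\ u-\n\in H^1(\R^2;\R^3),\ J(u)\in L^2(\R^2)\big\}.
\]
For $u\in\X$ the number $\deg u=\frac1{4\pi}\inte J(u)\,dx$ is an integer \cite{BC}. We consider the minimization problem
\begin{equation}\label{min}
E_k:=\inf\{E(u):\ u\in\X,\ \deg u=k\},\qquad k\in\mathbb Z .
\end{equation}
Since $|\nabla u|^2\ge2|J(u)|$, we have $E_k\ge8\pi|k|$. A minimizing sequence for (\ref{min}) may break into pieces of nonzero degree that move apart, and the question is whether this can be excluded.

Piette, Schroers and Zakrzewski \cite{PSZ} computed multisolitons numerically, and further computations \cite{Fo,We} indicate that minimizers exist in every degree. They need not be radial. On the rigorous side, Lin and Yang \cite{LY1} developed the concentration-compactness method for the planar model. Working mainly with a potential that is quartic at the vacuum, they obtained minimizers of degree $\pm1$ under a restriction on the coupling constants, which was relaxed by Li and Zhu \cite{LZ}. The three-dimensional theory is also confined to degree $\pm1$ \cite{Es,LY2}. For chiral magnets, higher degree minimizers have been found on bounded domains \cite{MSS}, where nothing can escape to infinity. To our knowledge, (\ref{min}) has not been shown to have a minimizer for any $|k|\ge2$. Our main result settles the question for all degrees.

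\begin{thm}\label{thm1}
Suppose that $\kappa>0$ and that $V$ satisfies (\ref{V}). Then $E_k$ is attained for every $k\in\mathbb Z$. Moreover, if $k\ne0$, every minimizing sequence $\{u^j\}$ has, after translations, a subsequence such that $\nabla u^j\to\nabla u$ and $J(u^j)\to J(u)$ in $L^2(\R^2)$ for some minimizer $u$.
\end{thm}

Our gluing argument resembles the energy comparison used by Guo, Zeng and Zhou \cite[Section 2 and Lemma 3.1]{GZZ} for a two-component condensate. They test the energy with two separated profiles. The result is the sum of the two individual energies plus a repulsive overlap of the two densities, and exponential decay makes the overlap negligible. The Skyrme term produces an overlap of the same kind between two solitons at distance $R$. It is quadratic in each tail, so its size is roughly $e^{-2mR}$. Here there is also a term that is linear in each tail. Its expected size is $e^{-mR}$, and its sign is reversed by rotating one soliton about $\n$.

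The use of such a rotation to produce attraction is well known. It appears in \cite{PSZ} and, for smooth solitons in three dimensions, in the work of Manton, Schroers and Singer \cite{Ma}. The difficulty is to prove that the linear term is really present. Minimizers of (\ref{E}) are not known to be smooth, and a priori they might decay too fast or even equal $\n$ outside a compact set. The next theorem rules this out.

\begin{thm}\label{thm2}
Let $u$ be a minimizer of (\ref{min}) with $k\ne0$, and put $z=u_1+iu_2$.
\begin{enumerate}
\item[\rm(i)] The integral $\inte e^{\tau|x|}\EE(u)\,dx$ is finite for $\tau<2m$ and infinite for $\tau>2m$.
\item[\rm(ii)] The far field amplitude
\[
\PP_u(t):=\lim_{r\nearrow m}\,(m^2-r^2)\inte e^{r(x_1\cos t+x_2\sin t)}z(x)\,dx
\]
exists for all $t\in\R$. It is real analytic and does not vanish identically.
\end{enumerate}
\end{thm}

The proof relies on linear equations with unbounded coefficients. Let $D\subset\R^2$ be open, let $A\in L^1_{\rm loc}(D)$ be a symmetric matrix field with $A\ge\frac12I$, and let $0\le c(x)\le c_0$. A function $\phi\in H^1(D)\cap L^\infty(D)$ has \emph{finite energy} if $\int_DA\nabla\phi\cdot\nabla\phi<\infty$. We say that $\gamma$ solves
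\begin{equation}\label{lin}
-\dv(A\nabla\gamma)+c\gamma=0\quad\text{in }D
\end{equation}
if $\gamma$ has finite energy and $\int_D(A\nabla\gamma\cdot\nabla\phi+c\gamma\phi)=0$ for all $\phi\in H^1_0(D)$ of finite energy.

\medskip
\noindent{\bf Proposition A.} {\em There is $r_0=r_0(c_0)>0$ with the following property. If $D$ is a disc of radius at most $r_0$ and $A\in L^1(D)$, then a solution of (\ref{lin}) that vanishes on a nonempty open set vanishes in $D$.}
\medskip

Proposition A is proved in the appendix by combining three known devices: the stream function (see \cite{Al}), division by a positive solution as in \cite{KSW}, and the double logarithmic estimate for maps of integrable distortion \cite{IS,MV}. Theorem \ref{thm2} leads to strict binding.

\begin{thm}\label{thm3}
If $k,l\neq0$ and both $E_k$ and $E_l$ are attained, then $E_{k+l}<E_k+E_l$.
\end{thm}

By Theorem \ref{thm1}, this inequality therefore holds for all nonzero $k$ and $l$.

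\begin{rem}
The condition $m>0$ cannot simply be dropped: for $V\equiv0$, dilation shows that there is no minimizer of nonzero degree. We make no claim about the smoothness or shape of minimizers. Lemma \ref{cap}, Proposition A and Lemma A use the dimension in an essential way, so our proof does not apply to the three-dimensional Skyrme model.
\end{rem}

In Section 2 we deduce Theorem \ref{thm1} from Theorem \ref{thm3}. Sections 3 and 4, which do not use Theorem \ref{thm1}, contain the proofs of Theorems \ref{thm2} and \ref{thm3}. The appendix is devoted to the linear equation (\ref{lin}).

After a dilation we may assume that $\kappa=1$. We write $\theta=\arccos u_3$ for the polar angle, and fix $\delta_0\in(0,\frac1{10})$ such that
\begin{equation}\label{delta}
m^2\le-V'(t)\le4m^2\qquad\text{for }\cos2\delta_0\le t\le1 .
\end{equation}

\section{Existence of Minimizers}

We begin with two elementary facts about $u\in\X$. The first is
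\begin{equation}\label{L2}
\|u-\n\|_{L^2}^2\le C\big(E(u)+E(u)^2\big).
\end{equation}
Indeed, $\theta^2\le CV(u_3)$ on $\{\theta\le\delta_0\}$. Hence $g=\min\{\theta,\delta_0\}^2$ satisfies $\|g\|_{L^2}\le C\|\nabla g\|_{L^1}\le CE(u)$, which bounds the measure of $\{\theta>\delta_0\}$.

For the second, fix a smooth function $f_0$ on $S^2$ with integral one, supported in the open lower hemisphere. Then
\begin{equation}\label{deg}
\deg u=\inte f_0(u)J(u)\,dx .
\end{equation}
To see this, write $(f_0-\frac1{4\pi})\,d\mathrm{vol}=d\lambda$ and extend $\lambda$ to a compactly supported form on $\R^3$. Approximating $u-\n$ in $H^1$ by test functions gives $\inte u^*d\lambda=0$.

The following lemma is a version of the decomposition in \cite{LY1,LY2}.

\begin{lem}\label{cc}
Let $\{u^j\}$ be a minimizing sequence for $E_k$, where $k\ne0$. Along a subsequence, there are points $y^{j,l}$ and maps $w^l\in\X$ of nonzero degree, $1\le l\le L$, such that $u^j(\cdot+y^{j,l})\to w^l$ a.e. and weakly in $H^1_{\rm loc}$, and
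\[
\sum_{l=1}^L\deg w^l=k,\qquad \sum_{l=1}^LE(w^l)\le E_k .
\]
\end{lem}

\noindent{\bf Proof.} By (\ref{L2}), $v^j=u^j-\n$ is bounded in $H^1$. Tile the plane by unit squares $S$, and call $S$ heavy if $\int_S|v^j|^2\ge\eta$. The Gagliardo--Nirenberg inequality gives
\[
|S\cap\{u^j_3<0\}|\le\int_S|v^j|^4\le C\|v^j\|_{L^2(S)}^2\|v^j\|_{H^1(S)}^2 .
\]
So the part of $\{u_3^j<0\}$ outside the heavy squares has measure at most $C\eta$. Since $J(u^j)$ is bounded in $L^2$, we can fix $\eta$ so that the integral of $|f_0(u^j)J(u^j)|$ outside the heavy squares is at most $\frac12$.

The number of heavy squares is bounded. Along a subsequence, they therefore stay within a bounded distance of finitely many points $y^{j,l}$ whose mutual distances tend to infinity. Let $w^l$ be the weak and a.e. limit of $u^j(\cdot+y^{j,l})$.

The components of $\partial_1u^j\times\partial_2u^j=J(u^j)u^j$ are $2\times2$ minors, so they pass to the limit in distributions. Being bounded in $L^2$, they converge weakly in $L^2$. Thus $w^l\in\X$, and lower semicontinuity on disjoint discs gives $\sum_lE(w^l)\le E_k$. The weak convergence also allows us to pass to the limit in $\int_{B_R(y^{j,l})}f_0(u^j)J(u^j)$. Letting $R\to\infty$ and using (\ref{deg}), we obtain $|k-\sum_l\deg w^l|\le\frac12$. Hence these two integers are equal. Finally, we discard the limits of degree zero. \qed

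\medskip
\noindent{\bf Proof of Theorem \ref{thm1}.} We first iterate Theorem \ref{thm3}.

\smallskip
\noindent{\bf Claim.} Let $k_1,\dots,k_L\ne0$ with $L\ge2$, and put $\Sigma=\sum_lE_{k_l}$. If every $E_d<\Sigma$ is attained, then $E_{k_1+\dots+k_L}<\Sigma$.
\smallskip

Put $s_l=k_1+\dots+k_l$. Suppose that $E_{s_{l-1}}\le E_{k_1}+\dots+E_{k_{l-1}}$ for some $2\le l\le L$, as is trivially the case for $l=2$. Then $E_{s_{l-1}}$ and $E_{k_l}$ are less than $\Sigma$, so both are attained. It follows that $E_{s_l}<E_{k_1}+\dots+E_{k_l}$, by Theorem \ref{thm3} if $s_{l-1}\neq0$ and trivially if $s_{l-1}=0$. The claim follows by induction.

Suppose that some $E_k$ is not attained. Since $E_k\ge8\pi|k|$, we can choose such a $k$ with $E_k$ smallest, and clearly $k\ne0$. Apply Lemma \ref{cc} and put $k_l=\deg w^l$, so that $\Sigma\le E_k$. If $L\ge2$, the claim gives $E_k<\Sigma\le E_k$, which is absurd. If $L=1$, then $w^1$ is a minimizer, contrary to the choice of $k$. Hence every $E_k$ is attained.

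The claim now shows that $L=1$ for every minimizing sequence, and so $E(w^1)=E_k$. Each of the three terms of the energy is lower semicontinuous, so each converges. Therefore, after translation, $\nabla u^j$ and $J(u^j)u^j$ converge strongly in $L^2$, and so does $J(u^j)$. \qed

\section{The Far Field of a Minimizer}

In this section $u$ is a minimizer of (\ref{min}). Constants may depend on $u$ and $V$.

\subsection{Decay estimates}

We first prove a maximum principle near the vacuum.

\begin{lem}\label{cap}
Let $0<\delta\le\delta_0$, and let $B$ be a disc with $\int_B|\nabla u|^2<4\pi$. If $\theta\le\delta$ on $\partial B$, then $\theta\le\delta$ a.e. in $B$. Moreover, $\|u-\n\|_{L^\infty(|x|>R)}\to0$ as $R\to\infty$.
\end{lem}

\noindent{\bf Proof.} Let $\Pi:S^2\to S^2$ preserve the longitude and replace $\theta$ by $\min\{\theta,(2\delta-\theta)_+\}$. Put $\tilde u=\Pi\circ u$ in $B$ and $\tilde u=u$ elsewhere. The map $\Pi$ is $1$-Lipschitz and is the identity on $\{\theta\le\delta\}$. Hence $\tilde u\in\X$, $|\nabla\tilde u|\le|\nabla u|$ and $|J(\tilde u)|\le|J(u)|$. Also
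\[
4\pi|\deg\tilde u-\deg u|\le\int_B|\nabla u|^2<4\pi,
\]
so the degrees agree. By (\ref{delta}), $V(\tilde u_3)\le V(u_3)$, with strict inequality on $B\cap\{\delta<\theta<2\delta\}$. By minimality this set is null. The function $\min\{(\theta-\delta)_+,\delta\}\in H^1_0(B)$ thus takes only two values, so it vanishes.

If $|x_0|$ is large, then $\|u-\n\|_{H^1(B_2(x_0))}$ is small. Hence $u-\n$ is uniformly small on some circle about $x_0$ of radius between $1$ and $2$, and the first assertion implies the second. \qed

\medskip
We fix $R_0\ge1+1/m$ such that $\theta\le\delta_0$ a.e. outside $B_{R_0}$, and set
\begin{equation}\label{rho}
\varrho=\varrho_u:=\EE(u)+\mathbf 1_{B_{2R_0}},\qquad M(\tau)=M_u(\tau):=\inte e^{\tau|x|}\varrho\,dx .
\end{equation}
We also fix a smooth cut-off $0\le\chi\le1$ with $\chi=0$ on $B_{R_0}$ and $\chi=1$ outside $B_{2R_0}$. The next lemma rests on the fact that the gradient terms in (\ref{E}) are quadratic in the angle of rotation about a fixed axis.

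\begin{lem}\label{angles}
Let $D$ be a disc, or the exterior of a disc, in which $\theta\le\delta_0$. For $i=1,2$, the function $\gamma_i=\arctan(u_i/u_3)$ solves an equation (\ref{lin}) in $D$ whose coefficients satisfy
\[
\tfrac12I\le A_i\le(1+|\nabla u|^2)I,\qquad \tfrac14m^2\le c_i\le2m^2,\qquad |c_i-m^2|\le C|u-\n| .
\]
In $D$, the quantities $|u-\n|$, $|z|$ and $|\gamma_1|+|\gamma_2|$ are comparable, and
\begin{equation}\label{comp}
\EE(u)\le C\sum_{i=1}^2\big(A_i\nabla\gamma_i\cdot\nabla\gamma_i+\gamma_i^2\big).
\end{equation}
\end{lem}

\noindent{\bf Proof.} By symmetry it suffices to treat $\gamma=\gamma_1$. Write $u=(\cos\beta\sin\gamma,\ \sin\beta,\ \cos\beta\cos\gamma)$. Then
\[
\EE(u)=|\nabla\beta|^2+A\nabla\gamma\cdot\nabla\gamma+V(\cos\beta\cos\gamma),\qquad
A=\cos^2\beta\,\big(I+\nabla^\perp\beta\otimes\nabla^\perp\beta\big).
\]
If $\phi\in H_0^1(D)$ has finite energy, replacing $\gamma$ by $\gamma+t\phi$ gives a map in $\X$. Its degree is continuous in $t$, hence constant. Differentiating the energy at $t=0$ yields (\ref{lin}) with $c=-V'(u_3)\cos\beta\,\frac{\sin\gamma}{2\gamma}$, and the bounds follow from (\ref{delta}). Finally, $J(u)^2\le A\nabla\gamma\cdot\nabla\gamma$, and $(\gamma_1,\gamma_2)$ is a smooth chart on $\{\theta\le2\delta_0\}$. This gives the remaining assertions. \qed

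\medskip
Let $w$ be a bounded Lipschitz function vanishing near $\partial D$. Testing (\ref{lin}) with $w^2\gamma$ gives, for $0<\eps<1$,
\begin{equation}\label{cacc}
\int_Dw^2\big(\eps A\nabla\gamma\cdot\nabla\gamma+c\gamma^2\big)\le\frac1{1-\eps}\int_D\gamma^2A\nabla w\cdot\nabla w .
\end{equation}

\begin{lem}\label{decay}
We have $M(\tau)<\infty$ for every $\tau<2m$.
\end{lem}

\noindent{\bf Proof.} Let $0<\mu<m$, and choose $\eps$ with $\mu^2<(1-\eps)m^2$. For $R$ large, $c_i-\mu^2/(1-\eps)$ is bounded below on $\{|x|>R\}$ by a positive constant independent of $R$. Take $w=\eta\,e^{\mu\min\{|x|,T\}}$, where $\eta$ is a cut-off with $\eta=0$ on $B_R$ and $\eta=1$ outside $B_{R+1}$. For $|x|>R+1$ we have $A_i\nabla w\cdot\nabla w\le\mu^2w^2(1+|\nabla u|^2)$. Adding (\ref{cacc}) for $i=1,2$ and using (\ref{comp}), we obtain
\[
\inte w^2\EE(u)\le C\|u-\n\|^2_{L^\infty(|x|>R)}\inte w^2\EE(u)+C(R),
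\]
where $C$ is independent of $R$ and $T$, and $C(R)$ is independent of $T$. By Lemma \ref{cap}, the first term on the right can be absorbed if $R$ is large. Letting $T\to\infty$ gives $M(2\mu)<\infty$. \qed

\medskip
We now turn to the variable $z=u_1+iu_2$. Outside $B_{R_0}$ we have
\begin{equation}\label{q}
\EE(u)=|\nabla z|^2+m^2|z|^2+q(z),\qquad q(z)=\sum_{l=1}^4h_l(z)\,p_l(z)^2 .
\end{equation}
Here the $p_l$ are the following real quadratic forms in $(z,\nabla z)$:
\[
p_1=\re(\bar z\,\partial_1z),\quad p_2=\re(\bar z\,\partial_2z),\quad p_3=\im(\partial_1\bar z\,\partial_2z),\quad p_4=|z|^2 .
\]
The coefficients are $h_1=h_2=h_3=(1-|z|^2)^{-1}$ and $h_4=|z|^{-4}\big(V(\sqrt{1-|z|^2})-m^2|z|^2\big)$, and they are smooth for $|z|\le\frac12$. Let $p_l(a,b)$ be the associated symmetric bilinear forms. The first variation of $q$ is
\[
q'(a)[b]=\sum_{l=1}^4\Big(Dh_l(a)b\;p_l(a)^2+4h_l(a)p_l(a)p_l(a,b)\Big).
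\]
Put $N(a)=|a|^2+|\nabla a|^2+p_3(a)^2$. Since $p_3(z)=u_3J(u)$, we have $N(z)\le C\varrho$ on all of $\R^2$. For $|a|,|b|\le1$,
\begin{equation}\label{p}
|p_l(a)|\le C\min\{N(a),N(a)^{1/2}\},\qquad |p_l(a,b)|\le CN(a)^{1/2}(|b|+|\nabla b|).
\end{equation}
Consequently, when $|a|\le\frac12$,
\begin{equation}\label{qb}
|q(a)|\le CN(a),\qquad |q'(a)[b]|\le CN(a)(|b|+|\nabla b|).
\end{equation}
We write $\langle a,b\rangle=\re\inte(\nabla a\cdot\nabla\bar b+m^2a\bar b)\,dx$ and $\|a\|^2=\langle a,a\rangle$.

\begin{lem}\label{EL}
Suppose that $\phi\in H^1(\R^2;\CC)\cap L^\infty$ vanishes on $B_{R_0}$ and that $\inte|\nabla z|^2|\nabla\phi|^2<\infty$. Then
\begin{equation}\label{el}
2\langle z,\phi\rangle+\int_{|x|>R_0}q'(z)[\phi]\,dx=0 .
\end{equation}
In particular, there are functions $g$ and $f=(f_1,f_2)$ such that
\begin{equation}\label{source}
(-\Delta+m^2)z=g+\dv f\ \text{ in }\R^2,\qquad |g|+|f|\le C\varrho .
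\end{equation}
\end{lem}

\noindent{\bf Proof.} By linearity we may assume that $\phi$ is real or purely imaginary. Then $p_3(z+t\phi)=p_3(z)+2tp_3(z,\phi)\in L^2$. For small $t$, define a new map by leaving $u$ unchanged in $B_{R_0}$ and by lifting $z+t\phi$ to the upper hemisphere elsewhere. It belongs to $\X$, and has the same degree by (\ref{deg}). Differentiating (\ref{q}) gives (\ref{el}). For any test function $\phi$ it follows that
\[
\langle z,\phi\rangle=\langle z,(1-\chi)\phi\rangle-\tfrac12\int_{|x|>R_0}q'(z)[\chi\phi]\,dx .
\]
The integrands on the right are linear in $(\phi,\nabla\phi)$, with coefficients bounded by $C\varrho$ in view of (\ref{qb}). This is (\ref{source}). \qed

\subsection{Proof of Theorem \ref{thm2}}

For $\zeta\in\CC^2$ write $\zeta^2=\zeta_1^2+\zeta_2^2$, and put
\[
\hat z(\zeta)=\inte e^{\zeta\cdot x}z\,dx,\qquad S_u(\zeta)=\inte e^{\zeta\cdot x}\,(g-\zeta\cdot f)\,dx .
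\]
If $M(\tau)<\infty$, then $\hat z$ is holomorphic for $|\re\zeta|<\tau/2$ and $S_u$ is holomorphic for $|\re\zeta|<\tau$. By Lemma \ref{decay} and (\ref{source}), $S_u$ is therefore holomorphic for $|\re\zeta|<2m$, and
\begin{equation}\label{S}
S_u(\zeta)=(m^2-\zeta^2)\hat z(\zeta)\qquad\text{for }|\re\zeta|<m .
\end{equation}
Hence $\PP_u(t)=S_u(m\cos t,m\sin t)$ exists and is real analytic. If $M(\tau)<\infty$ for some $\tau>2m$, then (\ref{S}) extends beyond $|\re\zeta|=m$ and $\PP_u\equiv0$. So both parts of the theorem follow once we show that $\PP_u\not\equiv0$.

Assume that $\PP_u\equiv0$. We prove in three steps that $u\equiv\n$, which contradicts $k\neq0$.

\medskip
\noindent{\em Step 1: If $\tau\ge\frac32m$ and $M(\tau)<\infty$, then
\begin{equation}\label{pt}
|u(x)-\n|\le C\tau^3M(\tau)e^{-\tau|x|}\qquad\text{for a.e. }|x|\ge R_0+1/m,
\end{equation}
with $C$ independent of $\tau$.}

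The function $t\mapsto S_u(m\cos t,m\sin t)$ is holomorphic in the strip $m\cosh(\im t)<\tau$ and vanishes on $\R$. Hence
\begin{equation}\label{van}
S_u(\zeta)=0\qquad\text{whenever }\zeta^2=m^2\text{ and }|\re\zeta|<\tau .
\end{equation}
Fix $x_0$ with $|x_0|\ge R_0+1/m$, and rotate the coordinates so that $x_0=(|x_0|,0)$. With $\mu=\sqrt{m^2+\xi^2}$, the fundamental solution of $-\Delta+m^2$ is
\[
G(x)=\frac1{4\pi}\int_\R e^{-\mu|x_1|+i\xi x_2}\,\frac{d\xi}{\mu},
\]
and it satisfies $|G|+|\nabla G|\le C/|x|$. Define
\[
G_\tau(x)=G(x)-\frac1{4\pi}\int_{\mu<\tau}e^{-\mu x_1+i\xi x_2}\,\frac{d\xi}{\mu}.
\]
Each subtracted wave has the form $e^{-\zeta\cdot x}$ with $\zeta=(\mu,-i\xi)$. Its convolution with $g+\dv f$ equals $e^{-\zeta\cdot x}S_u(\zeta)$, which is zero by (\ref{van}). Thus (\ref{source}) gives $z=G_\tau*g+\sum_l\partial_lG_\tau*f_l$.

We claim that
\begin{equation}\label{G}
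|G_\tau(x)|+|\nabla G_\tau(x)|\le Ce^{-\tau x_1}\big(\tau+|x|^{-1}\big).
\end{equation}
If $x_1\le1/\tau$, we estimate the two terms of $G_\tau$ separately, using $e^{-\mu x_1}\le e^{1-\tau x_1}$ for $0\le\mu<\tau$. If $x_1>1/\tau$, only the frequencies $\mu\ge\tau$ remain, and for them $e^{-\mu x_1}\le e^{1-\tau x_1}e^{-|\xi|/\tau}$. In both cases (\ref{G}) follows. Therefore
\[
|z(x)|\le Ce^{-\tau x_1}\inte\big(\tau+|x-y|^{-1}\big)e^{\tau|y|}\varrho(y)\,dy .
\]
It follows that the mean of $|z|$ over $B=B_{1/\tau}(x_0)$ is at most $C\tau M(\tau)e^{-\tau|x_0|}$. The disc $B$ lies outside $B_{R_0}$, and the mean of $|A_i|$ over $B$ is at most $C\tau^2$. Applying Lemma A of the appendix to $\gamma_1$ and $\gamma_2$, we obtain (\ref{pt}).

\medskip
\noindent{\em Step 2: $u=\n$ outside a bounded set.}

Let $\tau$ be as in Step 1. Use (\ref{cacc}) with $\eps=\frac12$ and $w=\eta\,e^{(\tau-m/2)\min\{|x|,T\}}$, where $\eta$ is a fixed cut-off with $\eta=0$ on $B_{R_0+1/m}$ and $\eta=1$ outside $B_{2R_0}$. By (\ref{comp}) and (\ref{pt}), and after letting $T\to\infty$, we get
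\[
\int_{|x|>2R_0}e^{(2\tau-m)|x|}\varrho\le C\tau^8M(\tau)^2\inte e^{-m|x|}(1+|\nabla u|^2)\le C\tau^8M(\tau)^2 .
\]
Since $\varrho\ge1$ on $B_{2R_0}$, we have $M(\tau)\ge e^{2R_0\tau}/(C\tau)$. So the integral over $B_{2R_0}$ is at most $Ce^{4R_0\tau}\le C\tau^2M(\tau)^2$. Altogether,
\begin{equation}\label{double}
M(2\tau-m)\le C\tau^8M(\tau)^2 .
\end{equation}
Put $\tau_j=m+2^{j-1}m$ for $j\ge0$. Then $M(\tau_0)<\infty$ by Lemma \ref{decay}, and $\tau_{j+1}=2\tau_j-m$. Hence (\ref{double}) gives
\[
2^{-j-1}\log M(\tau_{j+1})\le2^{-j}\log M(\tau_j)+C(j+1)2^{-j}.
\]
Summing, we find that $M(\tau_j)\le e^{R\tau_j}$ for some $R\ge 2R_0$ and all $j$. This forces $\varrho=0$ a.e. outside $B_R$, and so $u=\n$ there.

\medskip
\noindent{\em Step 3: $u\equiv\n$.}

Let $O$ be the unbounded component of the largest open set on which $u=\n$ a.e. Suppose that $O\ne\R^2$, and take $x_0\in\partial O$. Every circle about $x_0$ meets $O$ in a nonempty relatively open set. Since $\nabla u\in L^2$, there are arbitrarily small radii $r$ for which $u|_{\partial B_r(x_0)}$ is absolutely continuous, equals $\n$ on $\partial B_r(x_0)\cap O$, and traces a curve of length at most $\delta_0$. For small such $r$, Lemma \ref{cap} gives $\theta\le\delta_0$ in $B_r(x_0)$.

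By Lemma \ref{angles}, $\gamma_1$ and $\gamma_2$ solve equations of the form (\ref{lin}) in this disc, and they vanish on its intersection with $O$. Proposition A shows that $u=\n$ in $B_r(x_0)$. Thus $x_0\in O$, which is impossible. Hence $O=\R^2$, and Theorem \ref{thm2} is proved. \qed

\section{Strict Binding}

Let $u$ and $v$ be minimizers of degrees $k\ne0$ and $l\ne0$, and put $z_u=u_1+iu_2$ and $z_v=v_1+iv_2$. We use the same $R_0$ for both maps. Define the interaction $K$ and the overlap $\Omega$ by
\begin{align*}
K(y)&=\inte\Big(\nabla z_u(x)\cdot\nabla\bar z_v(x-y)+m^2z_u(x)\bar z_v(x-y)\Big)dx,\\
\Omega(y)&=\inte\varrho_u(x)\varrho_v(x-y)\,dx .
\end{align*}
The overlap plays the part of the interspecies term in \cite[Lemma 3.1]{GZZ}. As the densities are only known to be integrable, we estimate it on average in $y$. By Lemma \ref{decay},
\begin{equation}\label{overlap}
\inte e^{\tau|y|}\Omega(y)\,dy\le M_u(\tau)M_v(\tau)<\infty\qquad\text{for }0\le\tau<2m .
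\end{equation}

\begin{lem}\label{glue}
There is $C>0$ such that, for a.e. $y$ with $|y|>4R_0$,
\[
E_{k+l}\le E_k+E_l-2|K(y)|+C\,\Omega(y).
\]
\end{lem}

\noindent{\bf Proof.} We first record a pointwise estimate. If $|a|,|b|\le\frac14$, then
\begin{equation}\label{alg}
\big|q(a+b)-q(a)-q(b)-q'(a)[b]-q'(b)[a]\big|\le CN(a)N(b).
\end{equation}
Indeed, the contribution of one term $hp^2$ of $q$ consists of
\[
\big(h(a+b)-h(a)-Dh(a)b\big)p(a)^2+4\big(h(a+b)-h(a)\big)p(a)p(a,b),
\]
the same expression with $a$ and $b$ interchanged, and $h(a+b)\big(2p(a)p(b)+4p(a,b)^2\big)$. By (\ref{p}), each of these is $O(N(a)N(b))$.

Fix $y$ with $|y|>4R_0$ and $\Omega(y)<\infty$. Let $v^*$ be the minimizer obtained by translating $v$ by $y$ and rotating its values about $\n$ through the angle $\alpha=\arg K(y)$. Put
\[
a=z_u,\qquad b=e^{i\alpha}z_v(\cdot-y),\qquad \tilde a=\chi(\cdot-y)\,a,\qquad \tilde b=\chi b .
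\]
Then $\langle a,b\rangle=|K(y)|$. We also write $\varrho^*=\varrho_v(\cdot-y)$, $D_0=\R^2\setminus B_{R_0}$ and $D_y=\R^2\setminus B_{R_0}(y)$. Note that $N(a)+N(\tilde a)\le C\varrho_u$ and $N(b)+N(\tilde b)\le C\varrho^*$.

Define $w=u$ on $B_{R_0}$ and $w=v^*$ on $B_{R_0}(y)$. On $D_0\cap D_y$, let $w$ be the lift of $\tilde a+\tilde b$ to the upper hemisphere. Then $w_1+iw_2=\tilde a+\tilde b$ everywhere. Since $\Omega(y)<\infty$, we have $w\in\X$, and (\ref{deg}) gives $\deg w=k+l$. By (\ref{q}),
\begin{align*}
E(w)-E(u)-E(v)={}&\|\tilde a+\tilde b\|^2-\|a\|^2-\|b\|^2\\
&+\int_{D_0\cap D_y}q(\tilde a+\tilde b)-\int_{D_0}q(a)-\int_{D_y}q(b).
\end{align*}
The functions $a$ and $\tilde a$ differ only on $B_{2R_0}(y)$, where $\varrho^*\ge1$. Hence $\|\tilde a\|^2-\|a\|^2=O(\Omega(y))$, and likewise $\|\tilde b\|^2-\|b\|^2=O(\Omega(y))$. Since $a-\tilde a$ and $b-\tilde b$ have disjoint supports,
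\[
\langle\tilde a,\tilde b\rangle=\langle a,\tilde b\rangle+\langle\tilde a,b\rangle-\langle a,b\rangle .
\]
Because $\Omega(y)<\infty$, we may apply (\ref{el}) to $u$ with the test function $\tilde b$, and to $v^*$ with the test function $\tilde a$. This yields
\[
E(w)-E(u)-E(v)=-2|K(y)|+O(\Omega(y))+\inte H\,dx,
\]
where
\[
H=\mathbf 1_{D_0\cap D_y}\,q(\tilde a+\tilde b)-\mathbf 1_{D_0}\big(q(a)+q'(a)[\tilde b]\big)-\mathbf 1_{D_y}\big(q(b)+q'(b)[\tilde a]\big).
\]

It remains to check that $|H|\le C\varrho_u\varrho^*$. Outside $B_{2R_0}\cup B_{2R_0}(y)$ this is (\ref{alg}). On $B_{2R_0}$ we have $\tilde a=a$ and $\varrho_u\ge1$. There, by (\ref{qb}), each of $q(b)$, $q'(b)[a]$, $q(\tilde b)$ and $q'(\tilde b)[a]$ is $O(\varrho_u\varrho^*)$. This settles $B_{R_0}$ directly, and it settles $B_{2R_0}\setminus B_{R_0}$ after (\ref{alg}) is applied to $a$ and $\tilde b$. The disc $B_{2R_0}(y)$ is treated in the same way. \qed

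\medskip
\noindent{\bf Proof of Theorem \ref{thm3}.} Suppose that $E_{k+l}\ge E_k+E_l$. By Lemma \ref{glue}, $|K(y)|\le C\Omega(y)$ for a.e. $|y|>4R_0$. Since $K$ is bounded, (\ref{overlap}) shows that
\[
\hat K(\zeta)=\inte e^{\zeta\cdot y}K(y)\,dy
\]
is holomorphic for $|\re\zeta|<2m$. For $\zeta\in i\R^2$, the convolution theorem gives
\[
\hat K(\zeta)=(m^2-\zeta^2)\,\hat z_u(\zeta)\,\overline{\hat z_v(-\bar\zeta)} .
\]
By (\ref{S}) and analytic continuation,
\[
(m^2-\zeta^2)\hat K(\zeta)=S_u(\zeta)\,\overline{S_v(-\bar\zeta)}\qquad\text{for }|\re\zeta|<2m .
\]
Taking $\zeta=(m\cos t,m\sin t)$, we obtain $\PP_u(t)\overline{\PP_v(t+\pi)}=0$ for all $t\in\R$. This is impossible, because by Theorem \ref{thm2} both factors are real analytic and neither vanishes identically. \qed

\section{Appendix: Two Results on the Linear Equation}

\noindent{\bf Proof of Proposition A.} Let $\gamma$ vanish on a disc $D'\Subset D$. We argue in three steps.

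\smallskip
\noindent{\em Step 1: Approximation by bounded coefficients.} Let $A_j$ be obtained from $A$ by truncating its eigenvalues at $j$. Put $F_j(\phi)=\int_D(A_j\nabla\phi\cdot\nabla\phi+c\phi^2)$, so that $F_j$ increases to the corresponding form $F$ for $A$. Let $\gamma^j$ minimize $F_j$ on $\gamma+H_0^1(D)$. Then $|\gamma^j|\le\|\gamma\|_{L^\infty}$ and $F_j(\gamma^j)\le F(\gamma)$.

By monotonicity and lower semicontinuity, the weak limit $\gamma^\infty$ of any subsequence satisfies $F(\gamma^\infty)\le\liminf F_j(\gamma^j)\le F(\gamma)$. On the other hand, (\ref{lin}) gives $F(\gamma^\infty)=F(\gamma)+F(\gamma^\infty-\gamma)$. Hence $\gamma^\infty=\gamma$, and
\begin{equation}\label{conv}
F_j(\gamma^j-\gamma)=F_j(\gamma)-F_j(\gamma^j)\to0 .
\end{equation}

Next let $h_j$ minimize $F_j$ on $1+H^1_0(D)$. Then $0\le h_j\le1$ and $F_j(h_j)\le c_0|D|$. Since $-\dv(A_j\nabla(1-h_j))\le c_0$, Stampacchia's estimate \cite[Theorem 8.16]{GT} gives $1-h_j\le Cc_0r_0^2$. This estimate uses only the lower bound on $A_j$. We fix $r_0$ so that $h_j\ge\frac12$.

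\smallskip
\noindent{\em Step 2: Stream functions.} Put $v_j=\gamma^j/h_j$. The field
\[
X_j=h_j^2A_j\nabla v_j=A_j(h_j\nabla\gamma^j-\gamma^j\nabla h_j)
\]
belongs to $L^2(D)$ and is divergence free. Let $\psi_j\in H^1(D)$ satisfy $\nabla\psi_j=X_j^\perp$ and $\int_{D'}\psi_j=0$, and set $f_j=(v_j,\psi_j)$. Its Jacobian $\mathcal J_j=X_j\cdot\nabla v_j$ is nonnegative and bounded in $L^1(D)$, and
\begin{equation}\label{dist}
|Df_j|^2\le\mathcal K\mathcal J_j,\qquad \mathcal K:=8+|A|\in L^1(D).
\end{equation}
In particular, $Df_j$ is bounded in $L^1(D)$. By the Cauchy--Schwarz inequality,
\[
\int_{D'}|X_j|\le\|A\|_{L^1}^{1/2}F_j(\gamma^j-\gamma)^{1/2}+\Big(\int_{D'}|A|\,|\gamma^j|^2\Big)^{1/2}F_j(h_j)^{1/2}.
\]
The right side tends to zero, by (\ref{conv}) and dominated convergence. Hence $f_j\to0$ in $L^1(D')$.

\smallskip
\noindent{\em Step 3: A double logarithmic estimate.} Let $b(t)=1/\log(3+1/t)$. Then $0<b<1$ and $b'=b^2/(t(1+3t))$. It follows that
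\[
b'\le b^2/t\le b'+3,\qquad\text{and } b(t)/t\text{ is decreasing.}
\]
For $\eps=1/j$, consider the following smooth form on $\R^2$, where $t=|w|^2+\eps$:
\[
\lambda=\frac{b(t)-b(\eps)}{|w|^2}\,(w_1\,dw_2-w_2\,dw_1),\qquad d\lambda=2b'(t)\,dw_1\wedge dw_2 .
\]
Since $b(t)/t$ is decreasing, $b(t)-b(\eps)\le|w|^2b(t)/t$. Hence $|\lambda|^2\le b(t)^2/t\le b'(t)+3$.

Let $D''$ be any disc with $D'\subset D''\Subset D$. Choose $\eta\in C_c^\infty(D)$ with $0\le\eta\le1$ and $\eta=1$ on $D''$. Put $t_j=|f_j|^2+1/j$ and $I_j=\int_D\eta^2b'(t_j)\mathcal J_j$. As $f_j\in H^1$, Stokes' formula applies to $\eta^2f_j^*\lambda$. Together with (\ref{dist}), it gives
\[
I_j\le\int_D\eta|\nabla\eta|\,\big(b'(t_j)^{1/2}+\sqrt3\big)|Df_j|\le I_j^{1/2}\Big(\int_D\mathcal K|\nabla\eta|^2\Big)^{1/2}+C .
\]
So $I_j$ is bounded. The function $\Theta_j=\log\log(3+1/t_j)=-\log b(t_j)$ satisfies $|\nabla\Theta_j|\le2b'(t_j)^{1/2}|Df_j|$. Using (\ref{dist}) once more, we find that
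\[
\int_{D''}|\nabla\Theta_j|\le2I_j^{1/2}\|\mathcal K\|_{L^1}^{1/2}\le C .
\]
By Step 2, $\Theta_j\to\infty$ in measure on $D'$. The Poincar\'e inequality then shows that $\Theta_j\to\infty$ in measure on $D''$. Since $t_j\ge|\gamma^j|^2$ and $\gamma^j\to\gamma$ in measure, we conclude that $\gamma=0$ a.e. in $D''$. \qed

\medskip
The last lemma was used in Step 1 of the proof of Theorem \ref{thm2}. The device of selecting good circles is taken from Bella and Sch\"affner \cite{BS}.

\medskip
\noindent{\bf Lemma A.} {\em Let $\gamma$ solve (\ref{lin}) in a disc $B_r$, and let $\Lambda<\infty$ be the mean of $|A|$ over $B_r$. Then, with an absolute constant $C$,
\[
\|\gamma\|_{L^\infty(B_{r/2})}\le\frac{C\Lambda}{|B_r|}\int_{B_r}|\gamma|\,dx .
\]}

\noindent{\bf Proof.} By scaling we may take $r=1$. Put $\Gamma(s)=\|\gamma\|_{L^\infty(B_s)}$. Let $\frac12\le s<t\le1$ and $d=t-s$. From (\ref{cacc}) we get $\int_{B_{s+d/2}}|\nabla\gamma|^2\le C\Lambda d^{-2}\Gamma(t)^2$. Hence there is a radius $\sigma\in(s,s+d/2)$ such that $\gamma\in H^1(\partial B_\sigma)$ and
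\[
\int_{\partial B_\sigma}|\nabla\gamma|^2\le C\Lambda d^{-3}\Gamma(t)^2,\qquad\int_{\partial B_\sigma}|\gamma|\le Cd^{-1}\|\gamma\|_{L^1(B_1)} .
\]
Averaging over arcs of length $\ell\le1$ gives
\[
\Gamma_0:=\max_{\partial B_\sigma}|\gamma|\le C\big(\ell\Lambda d^{-3}\big)^{1/2}\Gamma(t)+C(\ell d)^{-1}\|\gamma\|_{L^1(B_1)} .
\]
Testing (\ref{lin}) in $B_\sigma$ with $(\pm\gamma-\Gamma_0)_+$ shows that $\Gamma(s)\le\Gamma_0$. Choosing $\ell$ to be a small multiple of $d^3/\Lambda$, we obtain
\[
\Gamma(s)\le\tfrac12\Gamma(t)+C\Lambda(t-s)^{-4}\|\gamma\|_{L^1(B_1)} .
\]
We iterate this along $s_i=1-\frac12(\frac9{10})^i$. Since $\Gamma$ is bounded and $\frac12(\frac{10}9)^4<1$, the lemma follows. \qed

\end{document}
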